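\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\nn}{\mathbf{n}}

\begin{document}

\title{Splash singularities for the two-phase\\ Stefan problem with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the two-phase Stefan problem with the Gibbs--Thomson law forms splash singularities in finite time, in every dimension $d\ge2$ and for all positive heat capacities and conductivities. Two pieces of the interface meet at one point, while the interface and the temperature in both phases keep bounded derivatives of every order. The singularities persist under perturbation of the data. We also find the possible shapes: a surface with one nondegenerate point of self-contact is a smooth limit of such final interfaces if and only if its mean curvature is the restriction of a smooth function on $\R^d$.
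\end{abstract}

\section{Introduction}

We prove that the front between a solid and its melt, moving by the Stefan problem with surface tension, can run into itself in finite time without losing any smoothness. We also determine, up to arbitrarily small errors, which shapes it can have at that moment. Heat is conducted in both phases, including the one that is squeezed out at the point of contact.

A collision of this kind is called a splash. It was first constructed for water waves \cite{WW} by starting from the collision and reversing time, which a parabolic equation does not allow. For the one-phase Muskat problem, Castro, C\'ordoba, Fefferman and Gancedo \cite{CCFG} found an argument that only goes forward. They unfold the fluid domain, so that the life span no longer depends on the distance between the colliding arcs. They then open a self-touching curve slightly, and the sign of the velocity closes the opening before that life span is over. We follow the same plan. The obstacle is the second phase. It fills the opening, it cannot be unfolded, and it leaves the equations without meaning once the two sheets have crossed.

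Let us state the problem. Let $U\subset\R^d$, $d\ge2$, be a smooth bounded domain, and put $n=d-1$. A closed embedded hypersurface $\Gamma(t)\subset U$ separates two open sets $\Om_1(t)$ and $\Om_2(t)$, the phases. We do not require any of these sets to be connected. The unit normal $\nu$ points into $\Om_2$, the mean curvature is $H=\operatorname{div}_\Gamma\nu$, and $V$ is the normal velocity. The heat capacity $c$ and the conductivity $\kappa$ take constant values $c_i,\kappa_i>0$ in $\Om_i$. We write $f^{(i)}$ for the restriction of $f$ to $\Om_i$, and $[f]=f^{(2)}-f^{(1)}$ on $\Gamma$. The temperature $u$ satisfies
\begin{align}
&c\,\pa_tu=\kappa\Delta u\quad\text{in }U\smallsetminus\Gamma(t),\qquad \pa_{\nu_U}u=0\quad\text{on }\pa U,\label{heat}\\
&[u]=0,\qquad[\kappa\,\pa_\nu u]=V\quad\text{on }\Gamma(t),\label{stefan}\\
&u=H\quad\text{on }\Gamma(t).\label{GT}
\end{align}
The latent heat and the surface tension have been absorbed into $u$, $c$ and $\kappa$.

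A solution is \emph{smooth} if $\Gamma(t)=X(M,t)$ for a smooth family of embeddings of a closed manifold $M$, and each $u^{(i)}$ is smooth in space and time up to the boundary. An initial datum is \emph{compatible} if it is the initial value of a smooth pair (interface and temperature) for which the errors in \eqref{heat}--\eqref{GT} vanish to infinite order at $t=0$. The datum of any smooth solution is compatible. Two data are close if their interfaces, and suitable extensions to $\overline U$ of their temperatures $u^{(i)}$, are close in $C^\infty$.

Global weak solutions, for equal material constants, are due to Luckhaus \cite{Lu}. Local classical solutions were obtained by Radkevich \cite{Ra} and by Escher, Pr\"uss and Simonett \cite{EPS}, and with kinetic undercooling by Chen and Reitich \cite{CR}. Had\v zi\'c and Guo \cite{HG} proved global regularity near flat fronts, and Meirmanov \cite{Me} studied the breakdown of classical solutions in radial symmetry. For a thermodynamically consistent version of the model, Pr\"uss, Simonett and Zacher \cite{PSZ} showed that solutions are global under a priori conditions. One of these is a uniform ball condition, which excludes self-contact by assumption.

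Loss of embeddedness is known for local flows such as surface diffusion \cite{GI,MS}, which make sense for immersed surfaces. It is also known for a viscous fluid surrounded by vacuum \cite{NS,CS,GG}. For Stefan problems with surface tension, the closest result we know is that of Lippoth \cite{Li}. He treats one phase in the plane, with Laplace's equation in place of the heat equation and with kinetic undercooling, and he continues the flow until the domain overlaps itself. A second phase can change the answer: it rules out the splash for two-fluid Euler interfaces \cite{FIL} and for the Muskat problem with equal viscosities \cite{GS}. To our knowledge the question has remained open for \eqref{heat}--\eqref{GT}.

A \emph{splash surface} is a smooth immersion $X_*:M\to U$ that is injective except for one pair of points $p_+\ne p_-$, and has the following form there. In orthonormal coordinates $(x,z)\in\R^n\times\R$ centered at $X_*(p_+)=X_*(p_-)$, the two sheets are graphs $z=h_\pm(x)$ with
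$$
h_\pm(0)=0,\qquad\nabla h_\pm(0)=0,\qquad D^2(h_+-h_-)(0)>0 .
$$
Pulling the sheets apart gives an embedded hypersurface. We orient $X_*$ by the normal that points into the phase containing the gap. We call $X_*$ \emph{balanced} if its mean curvature equals $\psi_0\circ X_*$ for some $\psi_0\in C^\infty(\R^d)$. A smooth solution on $[0,T)$, $T<\infty$, \emph{ends in a splash} if $X$ extends smoothly to $M\times[0,T]$, its final surface $X(\cdot,T)$ is a splash surface, and every derivative of $u^{(1)}$ and $u^{(2)}$ is bounded for $0\le t<T$. Our result is the following.

\begin{thm}\label{main}
Let $d\ge2$, $U$ and $c_1,c_2,\kappa_1,\kappa_2>0$ be arbitrary, and let $X_*$ be a splash surface in $U$.
\begin{itemize}
\item[(a)] If $X_*$ is balanced, there is a sequence of smooth solutions of \eqref{heat}--\eqref{GT} that end in a splash, and whose final surfaces converge to $X_*$ in $C^\infty$. The gap can be placed in either phase. The datum of each of these solutions has a neighborhood $\mathcal O$ in the set of compatible data with this property: every datum in $\mathcal O$ has a smooth solution, and every maximal smooth solution with datum in $\mathcal O$ ends in a splash.
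\item[(b)] Conversely, if $X_*$ is the final surface of a solution that ends in a splash, or a $C^\infty$ limit of such final surfaces, then $X_*$ is balanced.
\end{itemize}
\end{thm}

No symmetry is assumed. In the plane, being balanced means that the curvatures of the two arcs agree to first order at the contact point. Two externally tangent balls are balanced exactly when their radii are equal. There are balanced immersed spheres in every dimension, so a single particle can touch itself, and in the plane it can pinch in two with bounded curvature.

Two observations let us deal with the second phase. First, every derivative of the temperature on the side of the gap can be computed from the other side. Near the contact point we therefore need trace inequalities only in the phase that can be unfolded. Second, for a suitable energy, surface tension dissipates the $H^1$ norm of the highest time derivative of the interface. Thus the velocity near the contact point never has to be estimated by the heat flux in the gap. Energies obtained by differentiating the Stefan problem in time appear in \cite{HG}, and a priori estimates independent of the gap are used for one phase in \cite{CS}. For linear transmission problems with prescribed interfaces, such estimates go back to Li and Vogelius \cite{LV}; see \cite{DX} for higher derivatives. Our proof uses only classical elliptic and parabolic theory.

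In section 2 we construct nearly touching data whose velocity closes the gap. In section 3 we transfer the boundary values to the unfolded phase and prove an elliptic estimate that is independent of the gap. Section 4 contains the energy estimate, and section 5 deduces local existence from it. Part (a) of Theorem \ref{main} is proved in section 6. Part (b) and the examples are in section 7.

\section{Nearly touching interfaces with a closing velocity}\label{data}

In this section we fix coordinates near a splash surface $X_*$ and build the initial data. Exchanging the names of the phases and the signs of $\nu$ and $u$ preserves the form of \eqref{heat}--\eqref{GT}. We may therefore assume that the gap lies in $\Om_2$.

Choose $r_0,\gamma>0$ so that $D^2(h_+-h_-)\ge2\gamma I$ for $|x|\le2r_0$. Let $M_\pm\subset M$ be the two sheets over this ball, with $x$ as coordinate. Take a smooth $e:M\to\R^d$ with $e\cdot\nu>0$ along $X_*$, and with $e=\mp e_d$ on $M_\pm$. Put
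$$
\Psi(p,r)=X_*(p)+re(p),\qquad X_\rho(p)=\Psi(p,\rho(p)).
$$
For small $r_1$, the map $\Psi$ is a local diffeomorphism from $M\times[-2r_1,2r_1]$ into $U$. Moreover two distinct points have the same image only if they lie over the same $x$, with $|x|<r_0$, one in $M_+$ and the other in $M_-$. The vertical distance between the sheets of $X_\rho$ is
$$
g=h_+-h_--\rho|_{M_+}-\rho|_{M_-}.
$$
Fix $\eta\in(0,r_1)$ so small that, for $\|\rho\|_{C^2}\le\eta$, we have $D^2g\ge\gamma I$ and the minimum point $x_\rho$ of $g$ satisfies $|x_\rho|<r_0$. We call $\rho$ \emph{admissible} if $\|\rho\|_{C^2}<\eta$ and $\min g>0$. Then $X_\rho$ is an embedding. If instead $\min g=0$, then $X_\rho$ is a splash surface. In charts of $M$,
\begin{equation}\label{H}
V=(e\cdot\nu)\,\pa_t\rho,\qquad H(\rho)=-\Theta^{il}\pa_{il}\rho+\Theta^0,
\end{equation}
where $\nu$, $\Theta^{il}$ and $\Theta^0$ are smooth functions of $(p,\rho,\nabla\rho)$, and $e\cdot\nu$ and $(\Theta^{il})$ are uniformly positive.

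An admissible interface has two collars.
\begin{itemize}
\item[(C1)] The map $(p,r)\mapsto\Psi(p,\rho(p)-r)$ embeds $M\times(0,r_1)$ in $\Om_1$.
\item[(C2)] Given $r'\in(0,r_0)$, let $M'$ be $M$ minus the two discs $\{|x-x_\rho|<r'\}\subset M_\pm$. The map $(p,r)\mapsto\Psi(p,\rho(p)+r)$ embeds $M'\times(0,\min(r_1,\gamma r'^2/4))$ in $\Om_2$.
\end{itemize}
Indeed, a coincidence of two points, or of a point with $\Gamma$, would force $g(x)\le0$ in (C1). In (C2) it would force $g(x)<\gamma r'^2/2$ with $|x-x_\rho|\ge r'$. The collar (C1) is our unfolded domain. It has a fixed width and keeps $p_+$ and $p_-$ apart, as the conformal map does in \cite{CCFG}.

\begin{prop}\label{pdata}
Let $X_*$ be balanced. For small $\delta>0$ there are compatible data $(\rho^\delta,u^\delta)$ with $\rho^\delta$ admissible, and with the following properties. For every $m$, $\|\rho^\delta\|_{C^m}\le C_m\delta$. Every derivative of $u^\delta$ is bounded in each phase, uniformly in $\delta$. The interface $\hat\rho$ of the pair in the definition of compatibility has all its derivatives at $t=0$ bounded uniformly in $\delta$, and
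$$
\pa_t\hat\rho(p_\pm,0)>1 .
$$
\end{prop}

\begin{proof}
We may take $\psi_0\in C_c^\infty(U)$. By Borel's lemma there is a smooth $\psi$ with $\pa_t^j\psi(\cdot,0)=(\kappa_2\Delta/c_2)^j\psi_0$ for all $j$. This will be the temperature in the gap.

We first choose the motion of the interface. On the discs $B_\pm=\{|x|<r_2\}\subset M_\pm$ consider the problem
$$
H(\sigma)=\psi(X_\sigma,t)\quad\text{in }B_\pm,\qquad\sigma=s\quad\text{on }\pa B_\pm ,
$$
with real parameters $s$ and $t$. For $s=t=0$ it has the solution $\sigma=0$. If $r_2$ is small, the linearized Dirichlet problem is uniquely solvable and its solution with boundary value $1$ is positive. The implicit function theorem and elliptic regularity give a smooth solution $\sigma(x,s,t)$ for small $(s,t)$, with $\pa_s\sigma>0$. Let $\zeta\ge0$ be a cutoff supported in $B_+\cup B_-$ and equal to $1$ where $|x|\le r_2/2$. Define
$$
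\hat\rho(\cdot,t)=\zeta\,\sigma(\cdot,\lambda t-\delta,t),\qquad\rho^\delta=\hat\rho(\cdot,0).
$$
We fix $\lambda$ so large that $\pa_t\hat\rho(p_\pm,0)>1$ for $\delta=0$, and hence for small $\delta$. The function $\hat\rho$ is smooth in $(p,t,\delta)$, also at $\delta=0$, and $\rho^0=0$. For $\delta>0$ we have $\rho^\delta\le0$ and $\rho^\delta(p_\pm)<0$, so $\rho^\delta$ is admissible.

Next we choose the temperature. In the local coordinates $(p,r,t)\mapsto(\Psi(p,\hat\rho(p,t)+r),t)$, the operator $c_i\pa_t-\kappa_i\Delta$ has coefficients that are smooth in $(p,r,t,\delta)$. The coefficient of $\pa_r^2$ does not vanish. Cauchy data on $r=0$ therefore determine a formal solution in powers of $r$, and its coefficients are local differential expressions in the data. We prescribe on $r=0$
$$
v^{(1)}=H(\hat\rho),\quad\kappa_1\pa_\nu v^{(1)}=\kappa_2\pa_\nu\psi-V,\qquad
v^{(2)}=H(\hat\rho)-\psi,\quad\pa_\nu v^{(2)}=0,
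$$
where $V$ is the velocity of $X_{\hat\rho}$. Borel's lemma sums the two series to functions $v^{(i)}$ that are smooth in $(p,r,t,\delta)$ and supported in $|r|\le r_3$, with $r_3>0$ as small as we please. They solve their heat equations to infinite order on $r=0$.

By the choice of $\sigma$, the function $v^{(2)}$ vanishes identically over the discs $|x|\le r_2/2$. Since $x_{\rho^\delta}=O(\delta)$, we can use (C2) with $r'=r_2/4$ to regard $v^{(2)}$ as a smooth function on $\Om_2$, for an $r_3$ independent of $\delta$. In the same way (C1) makes $v^{(1)}$ a function on $\Om_1$. The pair $(v^{(1)},\psi+v^{(2)})$ satisfies \eqref{stefan} and \eqref{GT} for small $t$. Let $u^\delta$ be its value at $t=0$. This function vanishes near $\pa U$, and its derivatives are bounded uniformly in $\delta$.

Finally, take smooth $\hat u^{(i)}$ with $\pa_t^j\hat u^{(i)}(\cdot,0)=(\kappa_i\Delta/c_i)^ju^\delta$ in $\Om_i$ for all $j$. A formal power series that solves the heat equation is determined by its restriction to $t=0$. Hence $\hat u$ has the same Taylor series as $(v^{(1)},\psi+v^{(2)})$ at each point of $\Gamma(0)\times\{0\}$. Thus $(\hat\rho,\hat u)$ satisfies \eqref{heat}--\eqref{GT} to infinite order at $t=0$.
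\end{proof}

\section{Reduction to the unfolded phase}\label{unfold}

Here we prove three lemmas, valid at each fixed time, for a smooth pair $(\rho,u)$ that satisfies \eqref{heat} and \eqref{stefan} with $\rho$ admissible. The Gibbs--Thomson law is not used. We identify functions on $\Gamma$ with functions on $M$ through $X=X_\rho$. No constant in this section or the next depends on $\min g$.

The collar (C1) is a local diffeomorphism with uniform $C^2$ bounds, and it gives $\Om_1$ a uniform interior cone condition. Hence, for $s>0$ and $m>d/2$,
\begin{gather}
\|f\|_{H^{1/2}(M)}\le C\|f\|_{H^1(\Om_1)},\qquad\|f\|_{L^\infty(\Om_1)}\le C\|f\|_{H^m(\Om_1)},\label{trace}\\
\|f\|_{L^2(M)}+\|\nabla f\|_{L^2(M)}\le s\|f\|_{H^2(\Om_1)}+C_s\|f\|_{L^2(\Om_1)}.\label{trace2}
\end{gather}
In \eqref{trace2}, $\nabla f$ is the trace of the full gradient. We shall not use such inequalities in $\Om_2$ near the contact point.

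Put $a=\kappa/c$, $w_j=\pa_t^j\rho$, and $u_j=\pa_t^ju=(a\Delta)^ju$ in each phase. We use the norms
$$
\|u\|_m^2=\sum_{i=1,2}\|u\|_{H^m(\Om_i)}^2,\qquad|\rho|_m^2=\sum_{2j\le m}\|w_j\|_{H^{m-2j}(M)}^2,\qquad
T_m^{(i)}=\sum_{|\beta|\le m}\|\pa^\beta u^{(i)}\|_{L^2(M)},
$$
and $T_m=T_m^{(1)}+T_m^{(2)}$. Here $\pa^\beta$ is a Cartesian derivative in space.

We need some notation for error terms. In a fixed finite atlas of $M$, the derivative $\pa_t^j\pa_p^\alpha\rho$ is said to have \emph{order} $2j+|\alpha|$. A \emph{factor} is either a trace $\pa^\beta u^{(i)}$, with \emph{weight} $|\beta|$, or a derivative of $\rho$ of order $m\ge2$, with weight $m-1$. A \emph{monomial} is a product of factors and of a smooth function of $(p,\rho,\nabla\rho)$. Its weight is the sum of the weights of its factors. We write $R(l,m)$ for any finite sum of monomials in which $u$ has at most $l$ derivatives and the derivatives of $\rho$ have order at most $m$. By the chain rule and \eqref{heat}, $\pa_p$ raises each of $l$, $m$ and the weight by at most one, and $\pa_t$ raises each by at most two.

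Let $\theta=u\circ X$ and $\nn=\nu/(e\cdot\nu)$, so that $[\kappa\,\nn\cdot\nabla u]=w_1$. Differentiating in time gives, by induction,
\begin{align}
u_j^{(i)}&=\pa_t^j\theta+R(2j-1,2j),\label{dir}\\
[\kappa\,\nn\cdot\nabla u_j]&=w_{j+1}+R(2j,2j+1).\label{neu}
\end{align}
The weights are at most $2j$ and $2j+1$ respectively, and the remainders vanish for $j=0$. In particular \eqref{neu} expresses each $w_j$, recursively, through spatial derivatives of $\rho$ and $u$.

\begin{lem}\label{jump}
For $m\ge1$ there is a linear map $A_m(\nu)$ on symmetric $m$-tensors, smooth in the unit vector $\nu$, such that on $\Gamma$
$$
\nabla^mu^{(2)}=A_m(\nu)\nabla^mu^{(1)}+R(m-1,m+1),
$$
with a remainder of weight at most $m$. Namely $A_m=\mathcal C_2^{-1}\mathcal C_1$, where $\mathcal C_i(\nu)$ sends a tensor $Q$ to the list
$$
a_i^j(\operatorname{tr}^jQ)\big|_{\nu^\perp}\quad(0\le2j\le m),\qquad
\kappa_ia_i^j(\operatorname{tr}^jQ)(\nu,\cdot)\big|_{\nu^\perp}\quad(0\le2j\le m-1).
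$$
\end{lem}

\begin{proof}
Take an orthonormal frame containing $\nu$. The entries of the list are nonzero multiples of the components of $Q$ with exactly $2j$, respectively $2j+1$, normal indices, plus components with fewer normal indices. So $\mathcal C_i(\nu)$ is triangular and invertible.

Now apply $m-2j$ derivatives $\pa_p$ to the relation $[u_j]=R(2j-1,2j)$, which follows from \eqref{dir}. Apply $m-2j-1$ such derivatives to \eqref{neu}. The vectors $\pa_pX$ span $\nu^\perp$, so the resulting identities say that
$$
\mathcal C_2(\nu)\nabla^mu^{(2)}-\mathcal C_1(\nu)\nabla^mu^{(1)}=R(m-1,m+1).\qedhere
$$
\end{proof}

From now on $k\ge k_0:=d+4$. We introduce a low, an intermediate and a top norm:
\begin{gather*}
L_k=\big(1+\|u\|_{2k-2}^2+|\rho|_{2k-1}^2\big)^{1/2},\\
K=L_k+\|u\|_{2k-1}+T_{2k-1}+|\rho|_{2k},\qquad D=\|u\|_{2k}+|\rho|_{2k+1}.
\end{gather*}
All factors of weight at most $k$ are bounded pointwise in terms of $L_{k-1}$. For $\rho$ and $u^{(1)}$ this is the Sobolev inequality, since $2k-3>k+1+n/2$ and $2k-4>k+d/2$. For $u^{(2)}$ it then follows from $[u]=0$ and Lemma \ref{jump}, by induction on $m$. \emph{We allow constants to depend on $k$ and on an upper bound for $L_{k-1}$.}

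Every monomial below has weight at most $2k+1$, so at most one of its factors has weight greater than $k$. Therefore
\begin{equation}\label{tame}
\|R(l,m)\|_{L^2(M)}\le C(1+T_l+|\rho|_m).
\end{equation}
Lemma \ref{jump} and induction then give
\begin{equation}\label{T}
T_m\le C\big(1+T_m^{(1)}+|\rho|_{m+1}\big),\qquad m\le2k-1.
\end{equation}

\begin{lem}\label{interp}
For every $s>0$ we have $K\le sD+C_sL_k$.
\end{lem}

\begin{proof}
Call a quantity \emph{negligible} if it satisfies a bound of this form for every $s>0$. By \eqref{trace2}, $T^{(1)}_{2k-1}$ is negligible. The same holds for the traces of order at most $2k-1$ on $\pa U$, which stays away from $\Gamma$. By \eqref{T}, $T_{2k-2}$ is negligible and $T_{2k-1}\le C(D+L_k)$.

Integrate $|\nabla\pa^\beta u|^2$ by parts in each phase, for $|\beta|\le2k-2$. This bounds $\|u\|_{2k-1}^2$ by $C(D+L_k)$ times a negligible quantity. Hence $\|u\|_{2k-1}$ is negligible.

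We turn to $w_k$. By the H\"older and Sobolev inequalities we can choose $r'=r'(s)$ so that $\|w_k\|_{L^2(M\smallsetminus M')}\le s\|w_k\|_{H^1(M)}\le sD$. On $M'$ we use \eqref{neu} with $j=k-1$:
$$
\|w_k\|_{L^2(M')}\le C\big(\|\nabla^{2k-1}u^{(2)}\|_{L^2(M')}+T^{(1)}_{2k-1}+T_{2k-2}+L_k\big).
$$
Integration along the lines of the collar (C2) bounds the first term by $s\|u\|_{2k}+C_s\|u\|_{2k-1}$. So $\|w_k\|_{L^2(M)}$ is negligible.

The other terms of $|\rho|_{2k}$ are negligible by interpolation between $|\rho|_{2k-1}$ and $|\rho|_{2k+1}$. Finally $T_{2k-1}$ is negligible by \eqref{T}.
\end{proof}

\begin{lem}\label{elliptic}
We have $\|u\|_{2k}\le C(\|u_k\|_0+|\rho|_{2k+1}+K)$.
\end{lem}

\begin{proof}
Put $P=|\rho|_{2k+1}+K$, and let $s\in(0,1)$. In this proof $C$ is independent of $s$.

There is $r=r(s)>0$ such that the normals at any two points of $\Gamma$ at distance at most $4r$ agree up to sign, within an error $s$. Otherwise a $C^1$ limit of admissible interfaces would have two different tangent planes at one point. That is impossible, because $g\ge0$ in the limit. We also take $4r<\operatorname{dist}(\Gamma,\pa U)$ for all admissible $\Gamma$.

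Fix a finite partition of unity on $\overline U$ subordinate to balls of radius $r$. Let $\chi$ be one of its members, supported in the ball $B$, and put
$$
S_j=\|\chi\nabla^{2k-2j}u_j\|_0,\qquad S=S_0.
$$
It suffices to prove, for $0\le j\le k-1$,
\begin{equation}\label{step}
S_j^2\le CS_{j+1}^2+\mathcal E,\qquad\text{where}\quad\mathcal E=CsS^2+C_sP(S+P).
\end{equation}
Indeed $S_k\le\|u_k\|_0$. We iterate \eqref{step}, fix $s$ so small that the term $CsS^2$ is absorbed, and sum over the partition.

If $B$ does not meet $\Gamma$, then \eqref{step} is the usual interior or Neumann estimate for $a\Delta u_j=u_{j+1}$. Otherwise, rotate the axes so that $\nu$ is within $s$ of $\pm e_d$ on $\Gamma\cap2B$. Let $f=\pa^\beta u_j$, where $|\beta|=2k-2j-2$ and $\beta_d=0$. Define
$$
W_i=\chi\pa_if\quad(i\le n),\qquad W_d=\chi\kappa\pa_df.
$$
For $\nu=\pm e_d$, the quantities $\pa_if$ and $\kappa\pa_df$ are, up to sign, entries of the list in Lemma \ref{jump} with $m=2k-1$. Hence
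$$
[W]=G(\nu)\,\chi\nabla^{2k-1}u^{(1)}+\chi R(2k-2,2k),
$$
where $G$ is smooth and $G(\pm e_d)=0$. By \eqref{tame}, the last term has $H^1(M)$ norm at most $C_sP$. For the first term we use \eqref{trace} and the elementary inequality
\begin{equation}\label{mult}
\|\phi Y\|_{H^{1/2}(M)}\le C\|\phi\|_{L^\infty}\|Y\|_{H^{1/2}(M)}+C\|\phi\|_{C^{0,1}}\|Y\|_{L^2(M)}.
\end{equation}
We take for $\phi$ the product of $G(\nu)$ and a cutoff supported in $2B$ and equal to $1$ on $B$, so that $\|\phi\|_{L^\infty}\le Cs$. We obtain
\begin{equation}\label{W}
\|[W]\|_{H^{1/2}(M)}\le CsS+C_sP,\qquad\|W^{(1)}\|_{H^{1/2}(M)}+\|W^{(2)}\|_{H^{1/2}(M)}\le CS+C_sP.
\end{equation}

For functions $Y,Z$ supported in $B$, the divergence theorem gives
$$
\int_{\Om_1}(\pa_lY\pa_iZ-\pa_iY\pa_lZ)=\int_\Gamma Y\,\tau_{il}Z\,dS,\qquad\tau_{il}=\nu_l\nabla^\Gamma_i-\nu_i\nabla^\Gamma_l,
$$
and the same identity with the opposite sign in $\Om_2$. The tangential derivatives $\nabla_i^\Gamma$ are uniformly bounded from $H^{1/2}(M)$ to $H^{-1/2}(M)$. We take $Y=\chi\pa_if$ and $Z=\chi\kappa\pa_lf$, and sum over $i\le n$, $l\le d$ and both phases.

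For $l=d$ the two boundary terms add up to $-\int_\Gamma[W_i\tau_{id}W_d]\,dS$. Each term in the expansion of this jump contains a factor $[W]$, so it is bounded by $\mathcal E$, by \eqref{W}. For $l\le n$, both coefficients $\nu_i$ and $\nu_l$ of $\tau_{il}$ are at most $s$ in absolute value on $\Gamma\cap2B$. By \eqref{mult} and \eqref{W}, each boundary term is again bounded by $\mathcal E$. So are the interior terms in which $\chi$ is differentiated. With $\Delta'=\sum_{i\le n}\pa_i^2$, we are left with
$$
\int_{U\smallsetminus\Gamma}\kappa\chi^2\Big(\sum_{i\le n}|\nabla\pa_if|^2-\Delta'f\,\Delta f\Big)\le\mathcal E.
$$
Young's inequality and $\pa_d^2f=\Delta f-\Delta'f$ give
$$
\|\chi\nabla^2f\|_0^2\le C\|\chi\Delta f\|_0^2+\mathcal E\le CS_{j+1}^2+\mathcal E.
$$
This controls the derivatives of $u_j$ of order $2k-2j$ that contain $\pa_d$ at most twice. The others follow inductively from $\pa_d^2u_j=a^{-1}u_{j+1}-\Delta'u_j$. This proves \eqref{step}.
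\end{proof}

\section{Energy estimates up to the contact}\label{energy}

We now bring in the Gibbs--Thomson law. For the existence proof in the next section, we allow it to carry a small kinetic term:
\begin{equation}\label{GTe}
\theta=H(\rho)+\ep(\pa_t\rho-F).
\end{equation}
Here $0\le\ep\le1$ and $F(p,t)$ is a given smooth function with bounded derivatives. When $\ep>0$, constants may depend on $F$, but not on $\ep$. The Stefan problem is the case $\ep=0$.

By \eqref{neu},
$$
q:=[\kappa\,\nn\cdot\nabla u_{k-1}]=w_k+R_0,
$$
where $R_0=R(2k-2,2k-1)$ has weight at most $2k-1$. By \eqref{tame},
\begin{equation}\label{q}
\|q\|_{L^2}+\|R_0\|_{H^1}\le CK,\qquad\|q\|_{H^1}\le C(D+K).
\end{equation}

For $\ep>0$ we also need the structure of $\pa_tR_0$. It consists of a term $R(2k-1,2k+1)$ and of components of $\nabla^{2k}u^{(i)}$ with coefficients of weight at most one. A component with a tangential index is a combination of the derivatives $\pa_p$ of the traces $\nabla^{2k-1}u^{(i)}$. The purely normal component differs from $\Delta^ku^{(i)}=a_i^{-k}u_k^{(i)}$ by components with a tangential index, and $u_k^{(i)}$ is given by \eqref{dir}. Let $dp$ be a fixed smooth measure on $M$. Integrating the derivatives $\pa_p$ by parts, we find
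\begin{equation}\label{b}
\pa_tR_0=b\,\pa_t^k\theta+Z,\qquad\Big|\int_MZ\phi\,dp\Big|\le CK\|\phi\|_{H^1}+C(D+K)\|\phi\|_{L^2},
\end{equation}
where $b$ is a sum of monomials of weight at most one.

Define $J>0$, a smooth function of $(p,\rho,\nabla\rho)$, by $(e\cdot\nu)\,dS=J\,dp$. When $\ep|b|\le1/2$ we put $\omega=J/(1+\ep b)$. This function is bounded above and below, and its first derivatives in $p$ and $t$ are bounded. The energy is
$$
E_k=L_k^2+\int_{U\smallsetminus\Gamma}\kappa|\nabla u_{k-1}|^2+\ep\int_M\omega q^2\,dp .
$$

\begin{prop}\label{apriori}
Let $k\ge k_0$, and let $(\rho,u)$ be a smooth solution of \eqref{heat}, \eqref{stefan}, \eqref{GTe}. As long as $\rho$ is admissible and $\ep|b|\le1/2$,
$$
\frac{d}{dt}E_k\le CE_k .
$$
The constant depends on the solution only through an upper bound for $L_{k-1}$. It is independent of $\min g$ and of $\ep$.
\end{prop}

\begin{proof}
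We first bound $D$. Let $j\le k-1$ and $|\alpha|\le2k-1-2j$. Applying $\pa_t^j\pa_p^\alpha$ to \eqref{GTe} and using \eqref{H}, we get
$$
\Theta^{il}\pa_{il}\pa_p^\alpha w_j=\ep\pa_p^\alpha(w_{j+1}-\pa_t^jF)+R(2k-1,2k).
$$
The $H^2$ estimate for elliptic operators yields $\|w_j\|_{H^{2k+1-2j}}\le C(\|w_{j+1}\|_{H^{2k-1-2j}}+K)$. Descending from $j=k-1$, we find $|\rho|_{2k+1}\le C(\|\nabla w_k\|_{L^2}+K)$. With Lemma \ref{elliptic} this gives
\begin{equation}\label{D}
D\le C\big(\|u_k\|_0+\|\nabla w_k\|_{L^2}+K\big).
\end{equation}

Next we differentiate the main term of the energy. The transport theorem and the equation $\kappa\Delta u_{k-1}=cu_k$ give
$$
\frac12\frac{d}{dt}\int\kappa|\nabla u_{k-1}|^2+\int cu_k^2+I=-\frac12\int_\Gamma V[\kappa|\nabla u_{k-1}|^2]\,dS\le CK^2,
$$
where $I=\int_\Gamma[\kappa u_k\pa_\nu u_{k-1}]\,dS$. By \eqref{dir} with $j=k$ and \eqref{tame},
$$
I\ge\int_MJq\,\pa_t^k\theta\,dp-CK^2.
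$$
Differentiate \eqref{GTe} $k$ times, and insert $w_{k+1}=\pa_tq-\pa_tR_0$ and \eqref{b}. The result is
$$
(1+\ep b)\pa_t^k\theta=\pa_t^kH+\ep\pa_tq-\ep(Z+\pa_t^kF).
$$
Hence $I\ge I_1+I_2+I_3-CK^2$, with
$$
I_1=\int_M\omega q\,\pa_t^kH\,dp,\qquad I_2=\ep\int_M\omega q\,\pa_tq\,dp,\qquad I_3=-\ep\int_M\omega q(Z+\pa_t^kF)\,dp.
$$

Surface tension enters through $I_1$. We have $\pa_t^kH=-\Theta^{il}\pa_{il}w_k+R(0,2k+1)$. By \eqref{q}, the difference $\nabla(\omega q)-\omega\nabla w_k$ has $L^2$ norm at most $CK$. One integration by parts therefore gives
$$
I_1\ge C^{-1}\|\nabla w_k\|_{L^2}^2-C(D+K)K.
$$
By \eqref{q} and \eqref{b},
$$
I_2\ge\frac\ep2\frac{d}{dt}\int_M\omega q^2\,dp-CK^2,\qquad|I_3|\le C(D+K)K.
$$
Direct differentiation shows that $\frac{d}{dt}L_k^2\le C(DL_k+T_{2k-2}^2)$. Adding these inequalities, we obtain
$$
\frac{d}{dt}E_k+C^{-1}\big(\|u_k\|_0^2+\|\nabla w_k\|_{L^2}^2\big)\le C(D+K)K.
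$$
By \eqref{D} and Young's inequality, $\frac{d}{dt}E_k+C^{-1}D^2\le CK^2$. Lemma \ref{interp} with a small $s$ now gives $\frac{d}{dt}E_k\le CL_k^2\le CE_k$.
\end{proof}

Since $L_{k-1}^2\le CE_k$, the inequality for $k=k_0$ controls $E_{k_0}$ for a time that depends only on its initial value. For $k>k_0$ we have $L_{k-1}^2\le E_{k-1}$. So by induction every $E_k$ is controlled on that same time interval.

\section{Local existence for compatible data}\label{exist}

We need solutions that are smooth up to $t=0$, so we include a proof of their existence. The fixed point argument for $\ep>0$ follows Chen and Reitich \cite{CR}.

In this section $\mathcal H^l$, for noninteger $l$, is the parabolic H\"older space $C^{l,l/2}$. We use the classical Schauder theory \cite{LSU,So} for uniformly parabolic scalar equations in two fixed domains, with prescribed jumps of the solution and of its conormal flux, and a Neumann condition on $\pa U$. (Locally, a reflection turns this into a boundary value problem for a parabolic system.) The statement is as follows. Let $l>1$. Suppose that the interior coefficients and the source are in $\mathcal H^{l-1}$, the flux coefficients and flux data are in $\mathcal H^l$, and the jump of the solution and the initial datum are of class $l+1$. Suppose also that the compatibility conditions of the corresponding order hold. Then there is a unique solution of class $\mathcal H^{l+1}$ in each domain, and it is bounded in terms of these norms.

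\begin{prop}\label{local}
Consider a compatible datum with admissible interface, and let $(\hat\rho,\hat u)$ be a pair as in the definition of compatibility. Then \eqref{heat}--\eqref{GT} has a smooth solution on some interval $[0,\tau_0]$, and it agrees with $(\hat\rho,\hat u)$ to infinite order at $t=0$.
\end{prop}

\begin{proof}
Choose $F$ equal to $\pa_t\hat\rho$ near $t=0$. Then $(\hat\rho,\hat u)$ solves \eqref{heat}, \eqref{stefan}, \eqref{GTe} to infinite order at $t=0$, for every $\ep$. We first solve this system for fixed $\ep>0$.

Let $\theta^0$ be the initial temperature on the interface. Consider the functions $\bar\theta\in\mathcal H^{3/2}(M\times[0,\tau])$ with $\bar\theta(\cdot,0)=\theta^0$ and $\|\bar\theta-\theta^0\|_{\mathcal H^{3/2}}\le1$. With $\bar\theta$ in place of $\theta$, equation \eqref{GTe} is a quasilinear parabolic equation for $\rho$ on $M$. For small $\tau$ it has a unique admissible solution with the given initial value. This solution is bounded in $\mathcal H^{7/2}$, and $\pa_t\rho=\pa_t\hat\rho$ at $t=0$.

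Map $\Gamma(t)$ back to $\Gamma(0)$ by the displacement $(\rho(t)-\rho(0))e$, cut off in a tubular neighborhood. Then \eqref{heat}, \eqref{stefan} become a linear transmission problem as above, with $l=3/2$. Its compatibility conditions involve $\rho$ only through $\rho(0)$ and $\pa_t\rho(0)$, so they hold. Thus $\theta=u\circ X$ is bounded in $\mathcal H^{5/2}$, and $\|\theta-\theta^0\|_{\mathcal H^{3/2}}\le C\tau^{1/4}$. For small $\tau$, the map $\bar\theta\mapsto\theta$ is therefore a compact map of our convex set into itself. It is continuous by compactness and uniqueness, so Schauder's theorem gives a fixed point. The time $\tau$ depends only on $\ep$, on $F$, on piecewise $C^4$ bounds for the datum, and on lower bounds for $\min g$ and $\eta-\|\rho(0)\|_{C^2}$.

This solution is smooth. Let $\mathcal H^l_0$ consist of the functions in $\mathcal H^l$ whose time derivatives of order less than $l/2$ vanish at $t=0$. Only the Taylor series of $(\hat\rho,\hat u)$ at $t=0$ matters, so we may assume that this pair is defined and admissible on $[0,\tau]$. Put $\hat\theta=\hat u^{(1)}\circ X_{\hat\rho}$. We know that $\theta-\hat\theta\in\mathcal H_0^l$ for $l=3/2$. If this holds for some $l$, then \eqref{GTe} gives $\rho-\hat\rho\in\mathcal H_0^{l+2}$. In the fixed domains, $u-\hat u$ then solves a transmission problem with zero initial value. Its source and flux data are in $\mathcal H_0^l$, and its jump is smooth and flat at $t=0$. Hence $u-\hat u\in\mathcal H_0^{l+1}$, and $\theta-\hat\theta\in\mathcal H_0^{l+1}$. By induction the solution is smooth, and it agrees with $(\hat\rho,\hat u)$ to infinite order at $t=0$.

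Now let $\ep\to0$. For each $k$, the initial energy $E_k(0)$ is bounded independently of small $\ep$. Proposition \ref{apriori} and a continuity argument give $\tau_0>0$, independent of small $\ep$, with the following property. On $[0,\tau_0]$, as long as the solution exists, $E_{k_0}$ stays bounded, $\ep|b|\le1/2$, and $\min g$ and $\eta-\|\rho\|_{C^2}$ stay above half of their initial values. So the construction can be restarted with a fixed time step until $\tau_0$ is reached. The pieces match to infinite order.

By induction on $k$, the energy $E_k$ is bounded on $[0,\tau_0]$ for all $\ep$ below a threshold that depends on $k$. A subsequence therefore converges in $C^\infty$, and its limit solves \eqref{heat}--\eqref{GT}.
\end{proof}

\section{Closing the gap and concluding the construction}\label{close}

We now prove part (a) of Theorem \ref{main}. From here on $\ep=0$. By \eqref{neu}, the initial values of $w_j$ and $E_k$ are continuous functions of a compatible datum. For the data of Proposition \ref{pdata}, each $E_k(0)$ is bounded uniformly in $\delta$. So there are constants $A$ and $A'$, independent of $\delta$, such that $(\rho^\delta,u^\delta)$ belongs to the set $\mathcal O_\delta$ of compatible data with
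$$
\rho(0)\text{ admissible},\qquad\|\rho(0)\|_{C^2}<A'\delta,\qquad E_{k_0}(0)<A,\qquad w_1(p_\pm,0)>1.
$$
This set is open among compatible data. By Proposition \ref{local}, each of its elements has a smooth solution, and hence a maximal one.

Take any maximal smooth solution with datum in $\mathcal O_\delta$. Let $[0,T)$ be the largest interval on which its interface is given by an admissible $\rho$. By Proposition \ref{apriori} there is $\tau>0$, independent of $\delta$, such that $E_{k_0}\le2A$ for $t<\min(T,\tau)$. For those times $\|\pa_t\rho\|_{C^2}$ and $\|\pa_t^2\rho\|_{L^\infty}$ are bounded independently of $\delta$. After decreasing $\tau$, and for small $\delta$, we have there
$$
\|\rho\|_{C^2}\le\eta/2,\qquad\pa_t\rho(p_\pm,t)\ge1/2.
$$
Since $g(0,t)=-\rho(p_+,t)-\rho(p_-,t)$, it follows that
$$
0<g(0,t)\le2A'\delta-t .
$$
If $2A'\delta<\tau$, this forces $T\le2A'\delta$.

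By Proposition \ref{apriori} and induction, every $E_k$ is bounded on $[0,T)$. Hence $\rho$ extends smoothly to $M\times[0,T]$. Suppose that $\min g(\cdot,T)>0$. Then $\rho(T)$ is admissible, and the temperature also extends smoothly to $t=T$. The state at time $T$ is a compatible datum, because any smooth extension beyond $T$ can serve as $(\hat\rho,\hat u)$. If the solution exists beyond $T$, this contradicts the definition of $T$. If it does not, Proposition \ref{local} continues it smoothly, which contradicts maximality. Therefore $\min g(\cdot,T)=0$. So $X_{\rho(T)}$ is a splash surface, and $T$ is the maximal time.

It remains to bound the temperature pointwise. In $\Om_1$ this follows from \eqref{trace}. For $\Om_2$, recall that all the traces $\pa^\beta u^{(2)}$ are bounded, since every $L_k$ is. Given $m$, extend $u^{(2)}$ to $\Om_1$ by setting it equal to
$$
\zeta(r)\sum_{j\le m}\frac{(-r)^j}{j!}\nabla^ju^{(2)}(X(p))\big(e(p),\dots,e(p)\big)
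$$
in the collar (C1), and to zero outside it. Here $\zeta$ is a cutoff equal to $1$ near $r=0$ and to $0$ near $r=r_1$. The extension is of class $C^m$ across $\Gamma$, and it is bounded in $H^m(U)$ uniformly for $t<T$. The Sobolev inequality in the fixed domain $U$ now bounds every derivative of $u^{(2)}$. Thus the solution ends in a splash.

For the data $(\rho^\delta,u^\delta)$ themselves, all these bounds are uniform in $\delta$. Since $T\le2A'\delta$, we get $\|\rho(T)\|_{C^m}\le C_m\delta$ for every $m$. So the final surfaces converge to $X_*$ in $C^\infty$, and (a) is proved. \qed

\medskip
The collision takes place at a nonzero speed. Indeed $x_\rho=O(\delta)$ throughout, so $\frac{d}{dt}\min g=\pa_tg(x_\rho,t)\le-1/2$ for small $\delta$. The gap is therefore comparable to $T-t$.

\section{A description of the family of splash surfaces}\label{family}

We finish with part (b) of Theorem \ref{main} and with examples. Let $H_\pm(x)$ be the mean curvatures of the two sheets of a splash surface, and let $g=h_+-h_-$. The surface is balanced if and only if
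\begin{equation}\label{div}
H_+-H_-=g\,\varphi\quad\text{near the contact point, for some smooth }\varphi.
\end{equation}
Given $\psi_0$, take $\varphi=\int_0^1\pa_z\psi_0(x,h_-+sg)\,ds$. Given $\varphi$, take $\psi_0=H_-(x)+(z-h_-(x))\varphi(x)$ near the contact point. Elsewhere the surface is embedded, and a partition of unity completes $\psi_0$. This argument works in any coordinates in which both sheets are graphs.

Suppose that a solution ends in a splash at time $T$. For $t<T$ close to $T$, the two sheets are graphs with $g>0$, and the region between them belongs to one phase. By \eqref{GT},
$$
H_+(x,t)-H_-(x,t)=g(x,t)\int_0^1\pa_zu\big(x,h_-(x,t)+sg(x,t),t\big)\,ds.
$$
The integral is bounded in $C^\infty$ as $t\to T$. Passing to the limit along a subsequence, we obtain \eqref{div} for the final surface.

Next let balanced splash surfaces $X_j$ converge in $C^\infty$ to a splash surface $X_*$. In the coordinates of $X_*$ we have $H_{j,+}-H_{j,-}=g_j\varphi_j$ near the contact points $x_j$, and $x_j\to0$. The Taylor series of $g_j$ at $x_j$ starts with a quadratic form, and these forms converge to a definite one. Multiplication by a nonzero quadratic form is injective on homogeneous polynomials of each degree. By induction on the degree, the Taylor coefficients of $\varphi_j$ at $x_j$ therefore converge. Borel's lemma gives a smooth $\varphi$ such that $H_+-H_--g\varphi$ vanishes to infinite order at $0$. Since $g\ge\gamma|x|^2$, the quotient of this function by $g$ is smooth. So \eqref{div} holds for $X_*$, and (b) is proved. \qed

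\medskip
When $d=2$, the gap $g$ is $x^2$ times a positive smooth function. Then \eqref{div} reduces to the two conditions
$$
H_+(0)=H_-(0),\qquad H_+'(0)=H_-'(0).
$$

In any dimension, a splash surface that is symmetric about the tangent plane near its contact point has $H_+=H_-$, and so it is balanced. Two externally tangent balls of the same radius are an example, and part (a) then gives collisions of two nearly round particles. A connected example is the immersed sphere
$$
S^n\ni(x,s)\longmapsto(x,|x|^2s),\qquad h_\pm(x)=\pm|x|^2\sqrt{1-|x|^2},
$$
whose gap lies inside the particle. For $d=2$ it gives a drop that pinches in two, and for $d=3$ a biconcave drop that is pierced at its center. The inversion centered at the interior point $(e_1/2,0)$ preserves the symmetry and exchanges inside and outside. It gives a particle that touches itself from the outside. After a dilation and a translation, each of these examples fits in any container.

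On the other hand, two externally tangent balls of different radii are not balanced. By (b), no solution ends in a splash sufficiently close to that configuration. The theorem makes no claim about collisions in which some derivative of the interface or of the temperature blows up.

\begin{thebibliography}{99}
\bibitem{Lu} S. Luckhaus, Solutions for the two-phase Stefan problem with the Gibbs--Thomson law for the melting temperature, \emph{European J. Appl. Math.} 1 (1990).
\end{thebibliography}

\end{document}
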